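# Site percolation on planar graphs without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Russo–Seymour–Welsh inequality for site percolation on arbitrary planar graphs, with universal constants. We deduce that plane triangulations of minimum degree six have $p_c\le 1/2$, answering a question of Angel, Benjamini and Horesh. We also deduce that nonamenable plane triangulations have $p_c<1/2$, as Benjamini and Schramm conjectured in 1996. Their conjecture that superlogarithmic isoperimetry forces $p_c\le1/2$ is false: we give counterexamples satisfying a $d$-dimensional isoperimetric inequality for every $d<2$. Its conclusion does hold when $d$ exceeds a universal constant.

## 1. Introduction

All percolation is Bernoulli site percolation. A *plane triangulation* is the graph of a locally finite simplicial triangulation of $\mathbb R^2$. Degrees need not be bounded. For a vertex set $A$, let $\partial A$ be its outer vertex boundary and $\bar A=A\cup\partial A$. We write $\rho(A)=\sum_{v\in A}\rho(v)$. The Cheeger constant is $h=\inf|\partial A|/|A|$ over finite nonempty $A$.

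### Previous results

Site percolation on a triangulation is self-dual at $p=1/2$. The question is what this implies when the graph has no symmetry, as with a realization of a random tessellation.

Lower bounds on $p_c$ are known in considerable generality. Ziesche [Z] showed that a planar graph cannot have an almost surely unique infinite cluster at $p=1/2$. He deduced $p_c\ge1/2$ for stationary planar tessellations under a moment condition. Glazman, Harel and Zelesko [GHZ] proved that for $p\le1/2$ every planar graph has zero or infinitely many infinite clusters.

Much less is known about upper bounds. Benjamini and Schramm [BS1] conjectured that a bounded-degree plane triangulation has $p_c\le1/2$ whenever $|\partial A|\ge f(|A|)\log|A|$ with $f\to\infty$, and has $p_c<1/2$ whenever $h>0$. Angel, Benjamini and Horesh [ABH] asked whether minimum degree six implies $p_c\le1/2$. The best previous results I know are these.

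- Minimum degree six gives $p_c\le2/3$, and minimum degree seven gives $p_c<1/2$ (Haslegrave and Panagiotis [HP]).
- Every graph has $p_c\le1/(1+h)$ [BS1]. Transitive nonamenable triangulations have $p_c<1/2$ [BS2].
- Transient bounded-degree triangulations have $p_c\le1-p_0$ for a small universal $p_0>0$ (Peled [P]).
- Analogues of these conjectures hold for bond percolation (Georgakopoulos and Panagiotis [GP]).

The general crossing estimates of Köhler-Schindler and Tassion [KT] require the symmetries of $\mathbb Z^2$, so they do not apply here.

### New results

Throughout, $Q=1.001$, so that $Q/(Q-1)=1001$.

Let $G$ be a finite planar graph. Let $S,T$ be nonempty connected vertex sets that are disjoint and nonadjacent, and let $V$ be the set of the remaining vertices. A *crossing* is a path in $V$ from a neighbour of $S$ to a neighbour of $T$.

**Theorem 1.** There is a universal constant $C$ such that, if $p\le1/2$ and $\rho:V\to[0,\infty)$ satisfies $\rho(\gamma)\ge1$ for every crossing $\gamma$, then
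$$\mathbb P_p(\text{there is no open crossing})\ge\exp\Big(-C\sum_{v\in V}\rho(v)^Q\Big).$$

The least value of $\sum\rho^Q$ over such $\rho$ is called the $Q$-modulus of the crossings. By duality, every triangulated quadrilateral therefore satisfies
$$e^{-C\mathcal M^*}\le\mathbb P_{1/2}(\text{open left–right crossing})\le1-e^{-C\mathcal M},$$
where $\mathcal M$ and $\mathcal M^*$ are the $Q$-moduli of the left–right and top–bottom crossings.

**Theorem 2.** Every plane triangulation with all degrees at least six has $p_c\le1/2$.

The triangular lattice shows that this is sharp.

**Theorem 3.** Let $G$ be a plane triangulation.

(a) If $h>0$, then $p_c\le\frac12-c\left(\frac h{1+h}\right)^{2002}$, where $c>0$ is universal.

(b) If $\inf_A|\partial A|/|A|^{1-1/d}>0$ for some $d>1001$, then there is almost surely an infinite cluster at $p=1/2$.

With [GHZ], part (a) shows that every nonamenable plane triangulation has an interval of parameters with infinitely many infinite clusters.

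**Theorem 4.** For every $1<d<2$ there is a bounded-degree plane triangulation with $\inf_A|\partial A|/|A|^{1-1/d}>0$ and $p_c>1/2$. If one asks only for some $d>1$, then $p_c$ can be made arbitrarily close to $1$.

I have not optimized $Q$. The triangular lattice shows that Theorem 1 fails for exponents above $2$, and I do not reach $2$. The range $2\le d\le1001$ remains open. So do Benjamini's conjecture that transient bounded-degree triangulations percolate at $1/2$ [B], and Ziesche's question of which stationary tessellations have $p_c=1/2$.

The key new step is Lemma 5, a probabilistic analogue of Menger's theorem. We use the Harris and BK inequalities and Russo's formula as in [G].

## 2. A splitting lemma

In this section and the next, $G,S,T,V$ are as in Theorem 1 and $p\le1/2$.

**Lemma 5.** Let $m$ be the largest number of pairwise disjoint subsets of $V$ each of which contains an open crossing with probability at least $1/2$. Then
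$$2^{-48(m+1)}\le\mathbb P(\text{no open crossing})\le2^{-m}.$$

The proof starts by cutting a boundary into arcs, as in the versions of Zhang's argument in [BR, Z, GHZ].

*Proof.* The upper bound follows from independence.

For the lower bound, contract $S$ and $T$ to vertices $s$ and $t$, remove loops and parallel edges, and fix a planar embedding. The Jordan curve theorem gives:

> (J) If $x_1,x_2,x_3,x_4$ are distinct neighbours of $s$ in this cyclic order, then in $G-s$ every path from $x_1$ to $x_3$ meets every path from $x_2$ to $x_4$.

For a set $A$ of neighbours of $s$, put
$$L(A)=-\log_2\mathbb P(\text{no open crossing starts in }A).$$
By the Harris inequality $L$ is subadditive, and $L(\{v\})\le1$.

Suppose the lower bound fails, and put $k=2m+1$. Going around $s$, cut off consecutive arcs of neighbours, each as short as possible subject to $L\ge5$. Each arc has $L<6$. Since $48(m+1)\ge 24k+5$, we obtain disjoint arcs $A_0,\dots,A_{4k}$. An open crossing starts in any given arc with probability at least $31/32$. Because $p\le1/2$, the same holds for a closed crossing.

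Reveal the vertices of $A_0\cup A_4\cup\dots\cup A_{4k}$, the open clusters in $V$ that meet these arcs, and the neighbours in $V$ of those clusters. Call the revealed set $Z$. Conditionally on this exploration, the states in $V\setminus Z$ have their original product law.

For $1\le j\le k$, let $U_j$ be the union of the components of $V\setminus Z$ that meet $A_{4j-2}$. Call $j$ *fenced* if open crossings start in both $A_{4j-4}$ and $A_{4j}$. Both $U_j$ and this property are determined by the exploration. If $j$ is fenced, then $Z\cup\{t\}$ contains a path from $A_{4j-4}$ to $A_{4j}$. By (J), $U_j$ is then disjoint from every other $U_i$.

With probability at least $27/32$, open crossings start in $A_{4j-4},A_{4j-2},A_{4j}$ and closed crossings start in $A_{4j-3},A_{4j-1}$. On this event $j$ is fenced. Moreover the two closed crossings, joined through $t$, rule out any open path in $V$ from $A_{4j-2}$ to an arc $A_{4i}$, again by (J). So the open crossing from $A_{4j-2}$ avoids $Z$ and lies in $U_j$.

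Let $X_j$ be the conditional probability, given the exploration, that $j$ is fenced and $U_j$ contains an open crossing. Then $\mathbb EX_j\ge27/32$, so $\mathbb P(X_j\ge1/2)\ge22/32$. Hence for some outcome of the exploration, more than $k/2>m$ indices have $X_j\ge1/2$. The corresponding sets $U_j$ contradict the definition of $m$. ∎

## 3. The crossing inequality

The idea is as follows. If a crossing is likely, then crossings of much shorter stretches are very likely. By Lemma 5 each such stretch splits into several disjoint parts that are likely to be crossed. Repeating this forces the modulus to be large. We prove a weighted version, which is needed for Theorem 2.

### Heights

Suppose $\rho(\gamma)\ge\ell>0$ for every crossing. We may assume that $G$ is connected. Set $\rho=0$ on $S\cup T$. Let $b(v)$ be the least $\rho$-weight of a path from $S$ to $v$, including $v$, and put
$$a(v)=b(v)-\rho(v),\qquad I_v=[a(v),b(v)].$$
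If $u,v$ are adjacent then $a(v)\le b(u)$, so $I_u$ and $I_v$ intersect.

For an open interval $J=(x,y)\subset(0,\ell)$, let $S_J=\{b\le x\}$, and let $T_J$ be the component of $\{a\ge y\}$ containing $T$. These sets are connected, disjoint and nonadjacent. A *$J$-crossing* is a crossing between $S_J$ and $T_J$. A vertex $v$ is *$J$-active* if $I_v$ meets $J$. We need three facts.

**(i)** Every $J$-crossing has weight at least $|J|$, because the intervals of its vertices cover $J$.

**(ii)** If $J'\subset J$, every $J$-crossing contains a $J'$-crossing. To see this, extend it by an endpoint in $S_J\subset S_{J'}$ and one in $T_J\subset T_{J'}$. Then take the part strictly between its last visit to $S_{J'}$ and its next visit to $T_{J'}$. In the same way, every crossing contains a $(0,\ell)$-crossing.

**(iii)** Let $J_i=(x_i,y_i)\subset J$ satisfy $x_{i+1}\ge y_i+\delta$. If all $J$-active vertices of a $J$-crossing have $\rho<\delta$, then the $J_i$-crossings given by (ii) are disjoint.

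Indeed, a vertex after the last visit to $S_{J_{i+1}}$ has $b>x_{i+1}$. It is either $J$-active or has $a\ge y$, and in both cases $a\ge y_i$. So this whole final segment lies in $T_{J_i}$. It contains the $J_j$-crossings for $j>i$, while the $J_i$-crossing avoids $T_{J_i}$.

### The induction

Let $C_v$ be the open cluster of $v$ in $V$. Fix functions $r$ and $w$ on $V$ with
$$r(v)\ge\rho(v),\qquad w(v)\ge\mathbb P\big(\rho(C_v)>r(v)\big).\tag{1}$$
One may always take $r=\rho$ and $w=1$.

For $U\subset V$, let $\pi(U,J)$ be the probability that $U$ contains an open $J$-crossing. Let $e(U,J)$ be the sum of $w(v)r(v)^Q$ over the $J$-active $v\in U$. Put
$$M=2^{242},\qquad\varepsilon=\tfrac14(2M)^{-Q}.$$
Note that $(2M)^{Q-1}=2^{0.243}<5/4$.

**Proposition 6.** If $r(v)<|J|$ for all $J$-active $v\in U$, and $e(U,J)<\varepsilon|J|^Q$, then $\pi(U,J)<1/2$.

*Proof.* Take a counterexample $(U,J)$ with $|U|$ minimal, and put $\delta=|J|/(2M)$.

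Let $B$ be the set of $J$-active $v\in U$ with $r(v)\ge\delta$. If an open $J$-crossing passes through $v\in B$, then $\rho(C_v)\ge|J|>r(v)$ by (i). The probability that this happens for some $v\in B$ is at most $w(B)\le e(U,J)\delta^{-Q}<1/4$. So $U'=U\setminus B$ satisfies $\pi(U',J)>1/4$.

Cut $J$ into $2M$ intervals of length $\delta$, and let $J_1,\dots,J_M$ be the interiors of alternate ones. Each vertex of $U'$ is active for at most one $J_i$, and then has $r(v)<\delta$. Hence at least $M/2$ indices satisfy
$$e(U',J_i)\le\frac{2\varepsilon|J|^Q}{M}=4(2M)^{Q-1}\varepsilon\delta^Q<5\varepsilon\delta^Q.$$

For such an $i$, the set $U'$ cannot contain five disjoint sets with $\pi(\cdot,J_i)\ge1/2$. They would be nonempty, hence proper subsets of $U$, and by minimality each would have $e(\cdot,J_i)\ge\varepsilon\delta^Q$.

Lemma 5, applied to the graph induced by $S_{J_i}\cup T_{J_i}\cup U'$, now gives $\pi(U',J_i)\le1-2^{-240}$. By (iii) and the BK inequality,
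$$\pi(U',J)\le(1-2^{-240})^{M/2}\le e^{-2}<1/4.$$
This is a contradiction. ∎

**Corollary 7.** Suppose every crossing has weight at least $\ell$.

(a) If $r,w$ satisfy (1), $r<\ell$ on $U$, and $\sum_Uwr^Q<\varepsilon\ell^Q$, then $U$ contains an open crossing with probability less than $1/2$.

(b) Let $k\ge1$ be an integer and $\delta=\ell/(2k)$. Suppose $\rho<\delta$ on $V$ and $\sum\rho^Q<\varepsilon k\delta^Q/2$. Then the least number $N$ of closed vertices on a crossing satisfies
$$\mathbb EN\ge k/4,\qquad\mathbb P(N=0)\le2^{-k/2}.$$

*Proof.* Part (a) is Proposition 6 with $J=(0,\ell)$.

For (b), take $r=\rho$, $w=1$, and $k$ alternate intervals $J_i\subset(0,\ell)$ of length $\delta$. At least $k/2$ of them have $e(V,J_i)<\varepsilon\delta^Q$, and hence $\pi(V,J_i)<1/2$. By (iii), $N$ is at least the number of $i$ with no open $J_i$-crossing. This gives the first bound. The second follows from (iii) and the BK inequality. ∎

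*Proof of Theorem 1.* Let $E=\sum\rho^Q$. We may assume $E>0$.

Suppose first that $E$ is below a small universal constant $E_0$. Since $\rho\le E^{1/Q}$, Corollary 7(b) applies with $\ell=1$ and $k=\lfloor E^{-1/Q}/4\rfloor$. The probability of no open crossing is then at least $1-2^{-k/2}\ge e^{-E}$.

Now suppose $E\ge E_0$. By Corollary 7(a), a set $U$ that is crossed with probability at least $1/2$ either contains a vertex with $\rho\ge1$ or has $\sum_U\rho^Q\ge\varepsilon$. So $m\le E/\varepsilon$ in Lemma 5, which gives the lower bound $2^{-48(1/\varepsilon+1/E_0)E}$. ∎

## 4. From isoperimetry to crossings

Now let $G$ be a plane triangulation and $W$ a finite nonempty connected set. A *circuit* is a cycle that is disjoint from $W$ and surrounds it. We use the standard fact that the boundary of a finite connected set contains a cycle surrounding that set. It implies:

> (D) A set disjoint from $W$ meets every infinite path from $W$ if and only if it contains a circuit.

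A *disc* $\Lambda$ consists of a cycle with no chord outside it, called the *rim*, together with everything inside. We always assume that $\bar W$ lies strictly inside the rim. Discs exhaust $G$, since an outside chord can be used to shorten a cycle while enlarging its inside.

The next lemma is a level-set argument of the kind used for extremal length in [HS].

**Lemma 8.** Let $\mu$ be a positive function on the vertices, and let $\Phi:[0,\infty)\to(0,\infty)$ be nondecreasing. Suppose $|\partial A|\ge\Phi(\mu(\bar A))$ for every finite connected $A\supset W$. Put
$$\mathcal I=\int_0^\infty\Phi(x)^{-Q}\,dx.$$
Then for every disc $\Lambda$ there is $\rho:\Lambda\to[0,1/\Phi(0)]$ with $\sum\mu\rho^Q\le\mathcal I$ and $\rho(\gamma)\ge1$ for every circuit $\gamma$ in $\Lambda$.

*Proof.* The functions $\rho:\Lambda\to[0,1/\Phi(0)]$ with $\sum\mu\rho^Q\le\mathcal I$ form a compact convex set. By the minimax theorem, it suffices to find, for each random circuit $\gamma$ in $\Lambda$, one such function with $\mathbb E\rho(\gamma)\ge1$.

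Let $\eta(v)=\mathbb P(v\in\gamma)$. Let $b(v)$ be the least $\eta$-weight of a path from $W$ to $v$, and put $a=b-\eta$. Then $b\ge1$ on and outside the rim. For $0\le t<1$, the set $A_t=\{b\le t\}$ is finite, connected and contains $W$. Moreover
$$\partial A_t=\{a\le t<b\},\qquad\bar A_t=\{a\le t\}\subset\Lambda.$$

Define $\rho(v)=1/\Phi(\mu(\bar A_{a(v)}))$ if $a(v)<1$, and $\rho(v)=0$ otherwise. List the vertices with $a<1$ as $v_1,v_2,\dots$ in nondecreasing order of $a$. Then $\mu(\bar A_{a(v_i)})\ge\mu(v_1)+\dots+\mu(v_i)$, so $\sum\mu\rho^Q\le\mathcal I$.

On $\partial A_t$ we have $\rho\ge1/\Phi(\mu(\bar A_t))\ge1/|\partial A_t|$. Therefore
$$\mathbb E\rho(\gamma)=\sum\eta\rho\ge\int_0^1\rho(\partial A_t)\,dt\ge1.\qquad∎$$

**Lemma 9.** Suppose $0\le\rho\le1/20$ and every circuit in $\Lambda$ has weight at least $1$. Then the graph $\Lambda-W$ has disjoint, nonadjacent connected sets $S,T$ such that every crossing has weight at least $1/8$, and every circuit in $\Lambda$ contains a crossing.

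*Proof.* Call a path in $\Lambda-W$ from $\partial W$ to the rim *radial*. Every radial path meets every circuit in $\Lambda$. Let $S$ be a radial path of least weight. Let $F$ be the set of vertices of $\Lambda-W$ that cannot be joined to $S$ in $\Lambda-W$ by a path of weight less than $1/4$.

We claim that every circuit $v_1\dots v_n$ in $\Lambda$ meets $F$. Otherwise, join each $v_i$ to some $x_i\in S$ by a path $P_i$ of weight less than $1/4$. By minimality of $S$, its segment between $x_i$ and $x_{i+1}$ has weight less than $1/2$. This segment, the paths $P_i,P_{i+1}$ and the edge $v_iv_{i+1}$ form a closed walk of weight less than $1$. The winding numbers of these $n$ walks around a vertex of $W$ sum to $\pm1$. So one of them contains a circuit of weight less than $1$, a contradiction.

Thus $\Lambda\setminus(W\cup F)$ contains no circuit. By (D), some infinite path from $W$ avoids this set, so $F$ contains a radial path $T$. Every path from $S$ to $T$ in $\Lambda-W$ has weight at least $1/4$. Hence $S,T$ are disjoint and nonadjacent, and crossings have weight at least $1/4-2/20>1/8$. Every circuit in $\Lambda$ meets both $S$ and $T$, so it contains a crossing. ∎

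From now on we apply Corollary 7 with the roles of open and closed exchanged.

*Proof of Theorem 3(b).* The hypothesis gives $|\partial A|\ge c|\bar A|^{1-1/d}$ for some $c>0$. Take $\mu=1$ and $\Phi(x)=c\max(x,|\bar W|)^{1-1/d}$. Since $Q(1-1/d)>1$, we can choose $W$ so large that $\Phi(0)\ge20$ and $\mathcal I<\varepsilon8^{-Q}$.

By Lemmas 8 and 9 and Corollary 7(a), each disc contains a closed circuit with probability less than $1/2$. So with probability at least $1/2$ there is no closed circuit at all. By (D) there is then an infinite open cluster. The zero–one law completes the proof. ∎

## 5. Minimum degree six

Let $G$ be as in Theorem 2, and let $X$ be its set of vertices of degree at least seven. If $X$ is empty, then $G$ is the triangular lattice and $p_c=1/2$ [K]. So assume $X\ne\emptyset$, and let $R(v)$ be the graph distance from $v$ to $X$. We use three known facts.

1. On the triangular lattice with parameter below $1/2$, the radius of the cluster of a vertex has an exponential tail [K].
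2. A disc triangulation with $n$ boundary vertices and all internal degrees at least six has at most $(n+3)^2/12$ vertices [ABH].
3. If $n\le R(v)$, the ball of radius $n$ around $v$ spans an embedded copy of the lattice hexagon of side $n$.

For fact 3, make all faces equilateral, so that the surface is CAT(0) [BH, II.4.1]. Unfolding around $v$ gives a local isometry from the flat hexagon into the surface. Such a map is an isometric embedding [BH, II.4.14].

The graph $G$ may be amenable, but it becomes nonamenable once its flat regions are given little weight.

**Lemma 10.** For every $\sigma>0$ there is $C_\sigma$ such that every finite $A$ satisfies
$$\sum_{v\in\bar A}e^{-\sigma R(v)}\le C_\sigma|\partial A|.$$

*Proof.* The graph $H$ induced by $\bar A$ is planar, so its degrees sum to at most $6|\bar A|$. Hence
$$\sum_{v\in A}(\deg v-6)+\sum_{v\in\partial A}\deg_Hv\le6|\partial A|.$$
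Put $Y=\partial A\cup(A\cap X)$. Since $\deg v\le7(\deg v-6)$ on $X$, we get $\sum_{v\in Y}\deg_Hv\le42|\partial A|$.

Let $N_n$ be the number of vertices of $\bar A$ at distance $n$ from $Y$. Then $N_0+N_1\le84|\partial A|$. Note also that $R(v)\ge d(v,Y)$ for all $v\in\bar A$.

Suppose $v\in\bar A$ is at distance $n\ge2$ from $Y$. A geodesic from $v$ to $Y$ contains a vertex $u\in A$ with $d(u,Y)=\lceil n/2\rceil\ge d(u,v)$. By fact 3, the ball of radius $\lceil n/2\rceil$ around $u$ has at most $7n^2$ vertices. Thus $N_n\le7n^2N_{\lceil n/2\rceil}$.

Iterating gives $N_n\le e^{C\log^2(n+2)}|\partial A|$. Multiply by $e^{-\sigma n}$ and sum over $n$. ∎

*Proof of Theorem 2.* Fix $p>1/2$. Constants in this proof depend only on $p$.

Let $B_v$ be the ball of radius $\lfloor R(v)/2\rfloor$ around $v$. Let $w(v)$ be the probability that the closed cluster of $v$ is not contained in $B_v$. By facts 1 and 3, $w(v)\le Ce^{-3\sigma R(v)}$ for some $\sigma>0$.

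Let $W$ be a large finite connected set meeting $X$. By fact 2 and Lemma 10, Lemma 8 applies with
$$\mu(v)=e^{-\sigma R(v)},\qquad\Phi(x)=\max\big(\sqrt{12|W|}-3,\ x/C_\sigma\big).$$
As $|W|\to\infty$, we have $\Phi(0)\to\infty$ and $\mathcal I\to0$.

Given a disc $\Lambda$, take $\rho$ from Lemma 8, extend it by zero, and put $r(v)=\rho(B_v)$. Then (1) holds for closed clusters in any subgraph of $G$.

If $u\in B_v$, then $d(u,v)\le R(v)/2\le R(u)\le3R(v)/2$. By fact 3, both $|B_v|$ and the number of $v$ with $u\in B_v$ are at most $C(1+R(u))^2$. Consequently
$$\sum_vw(v)r(v)^Q\le\sum_vw(v)|B_v|\sum_{u\in B_v}\rho(u)^Q\le C\sum_u(1+R(u))^4e^{-2\sigma R(u)}\rho(u)^Q\le C'\mathcal I.$$

Fix $W$ with $\Phi(0)\ge20$ and $C'\mathcal I<\varepsilon8^{-Q}$. By Lemma 9 and Corollary 7(a), the set $\{v\in\Lambda:r(v)<1/8\}$ contains a closed circuit with probability less than $1/2$.

It remains to treat circuits through the other vertices. No $B_v$ contains a circuit, since by fact 3 a cycle in $B_v$ surrounds no vertex of $X$. So a closed circuit passes through $v$ with probability at most $w(v)$. Also
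$$\sum_{v:\,r(v)\ge1/8}w(v)\le8^Q\sum_vw(v)r(v)^Q<\varepsilon<1/4.$$

Hence every disc contains a closed circuit with probability less than $3/4$. By (D), an infinite open cluster exists with probability at least $1/4$. ∎

## 6. Nonamenable triangulations

For a finite set $W$, let $\Psi(W)$ be the number of vertices of $\partial W$ adjacent to an infinite open path that avoids $\bar W$. A similar quantity is central in [DERST].

The next lemma holds on every infinite connected locally finite graph. Its proof compares Russo's formula with the fluctuations of a cluster, in the spirit of [HH].

**Lemma 11.** Let $W_0$ be finite, nonempty and connected, and let $0<\alpha\le1$. Suppose $\mathbb E_{1/2}\Psi(W)\ge\alpha|\bar W|$ for every finite connected $W\supset W_0$. Then $p_c\le1/2-\alpha^2/4096$.

*Proof.* Fix a finite set $\Lambda\supset\bar W_0$ and declare all vertices outside it open. Let $\mathcal W$ be the finite family of connected sets $W\supset W_0$ with $\bar W\subset\Lambda$. For $W\in\mathcal W$ and $p\in[1/4,1/2]$, define:

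- $F_W$, the event that no open path in $G-W$ joins $\partial W$ to $\Lambda^c$;
- $L_W(p)=-\log\mathbb P_p(F_W)$;
- $\psi_W(p)$, the expected number of vertices of $\partial W$ adjacent to an open path that reaches $\Lambda^c$ and avoids $\bar W$.

The set of vertices counted by $\psi_W$ is independent of the states on $\partial W$. If they are all closed, then $F_W$ occurs. Jensen's inequality gives $\mathbb P_p(F_W)\ge(1-p)^{\psi_W}$, so
$$L_W\le\psi_W.\tag{2}$$

*Claim.* Let $0<\zeta\le1$. If $\psi_K(p)\ge\zeta|\bar K|$ for all $K\in\mathcal W$, then for all $W\in\mathcal W$,
$$\zeta|\bar W|\le L_W'(p)\le64L_W(p)/\zeta.\tag{3}$$

To prove this, let $K$ be the union of $W$ and the open clusters of $G-W$ meeting $\partial W$. Then $F_W=\{K\in\mathcal W\}$, and each possible value of $K$ in $\mathcal W$ has probability $p^{|K\setminus W|}(1-p)^{|\partial K|}$. Let $i,j,\tau$ be the conditional means of $|K\setminus W|$, $|\partial K|$, $|\bar K|$ given $F_W$. Then $i+j\le\tau$, and differentiation gives
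$$L_W'=\frac j{1-p}-\frac ip.$$

On $F_W$, the pivotal vertices are exactly those counted by $\psi_K$. Given $K$, the states outside $\bar K$ have their original law. So Russo's formula gives
$$L_W'=\frac{\mathbb E_p[\psi_K\mid F_W]}{1-p}\ge\zeta\tau\ge\zeta|\bar W|.$$

Put $x=\zeta/32$. Apply Jensen's inequality to the likelihood ratio of $K$, and use $\log(1+y)\ge y-y^2$ for $|y|\le1/2$. This gives
$$0\ge\log\mathbb P_{p-x}(F_W)\ge-L_W+i\log\Big(1-\frac xp\Big)+j\log\Big(1+\frac x{1-p}\Big)\ge-L_W+xL_W'-16x^2\tau.$$
Since $\tau\le L_W'/\zeta$, we get $L_W\ge xL_W'/2$. This proves the claim.

Now let
$$\kappa(p)=\min_{W\in\mathcal W}L_W(p)/|\bar W|\in(0,1].$$
At $p=1/2$ the claim applies with $\zeta=\alpha$, so $\kappa(1/2)\ge\alpha^2/64$.

By (2), the claim also applies at each $p$ with $\zeta=\kappa(p)$. So every minimizing $W$ satisfies $L_W'(p)/|\bar W|\le64$. As $\kappa$ is a minimum of finitely many smooth functions, it is Lipschitz, with $\kappa'\le64$ almost everywhere. Thus
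$$\kappa(p)\ge\alpha^2/64-64(1/2-p).$$

For $1/2-\alpha^2/4096<p\le1/2$, this keeps $\mathbb P_p(F_{W_0})$ bounded away from $1$, uniformly in $\Lambda$. Hence there is an infinite cluster with positive probability. ∎

*Proof of Theorem 3(a).* Put $g=h/(1+h)$, so that $|\partial A|\ge g|\bar A|$ for all finite $A$. Let $W$ be finite and connected, with $n=|\bar W|$ large, and take $p=1/2$.

Apply Lemma 8 with $\mu=1$ and $\Phi(x)=g\max(x,n)$. For each disc $\Lambda$ we obtain $\rho$ with
$$\rho\le\frac1{gn},\qquad\sum\rho^Q\le1001\,g^{-Q}n^{1-Q}.$$
Take $S,T$ from Lemma 9. The hypotheses of Corollary 7(b) hold with $\ell=1/8$ and $k=\lfloor c_1g^{1001}n\rfloor$, where $c_1>0$ is a small universal constant. So the least number $N_\Lambda$ of open vertices on a circuit in $\Lambda$ satisfies $\mathbb EN_\Lambda\ge k/4$.

The vertices counted by $\Psi(W)$, together with the closed vertices outside $\bar W$, meet every infinite path from $W$. (Consider the last vertex of the path in $\bar W$.) By (D) they contain a circuit, and this circuit has at most $\Psi(W)$ open vertices.

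As $\Lambda$ exhausts $G$, the bounded variables $N_\Lambda$ therefore decrease to a limit that is at most $\Psi(W)$. Thus, for $n$ larger than a constant depending on $h$,
$$\mathbb E_{1/2}\Psi(W)\ge k/4\ge c_1g^{1001}n/8.$$
Now apply Lemma 11 with $W_0$ large. ∎

## 7. Counterexamples

The construction is a hierarchical graph of diamond type, thickened by square grids. The hierarchy carries closed paths at all scales, and the grids supply the isoperimetric inequality.

### Construction

A *layered graph* of height $s$ is a finite plane graph whose vertices lie on the lines $y=1,\dots,s$. The vertices on each line are joined consecutively into a path, called a *row*. All other edges run between consecutive rows. To *concatenate* layered graphs of equal height, place them side by side and join corresponding rows end to end by new edges.

Fix integers $m\ge1$ and $k\ge3$. Take a rhombus of the triangular lattice with $m$ rows of $m$ vertices. Add a bottom *pole* adjacent to its whole first row, and a top pole adjacent to its whole last row. Replace each nonhorizontal edge by a bundle of $k$ parallel edges. The resulting layered multigraph $H$ has $\lambda+1$ rows and $N$ nonhorizontal edges, where
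$$\lambda=m+1,\qquad N=(2m^2-m+1)k>\lambda^2.$$
Put $\beta=\log N/\log\lambda>2$.

We define layered graphs $K_j$ of height $s_j$ recursively. Let $K_0$ be a single vertex, serving as both poles. Let $K_j^+$ be the concatenation of $K_j$ with an $s_j\times s_j$ square grid on its right. To form $K_{j+1}$:

1. Replace each nonhorizontal edge of $H$ by a copy of $K_j^+$.
2. Join the lower and upper ends of that edge to the bottom and top poles of this copy of $K_j$.
3. Concatenate the copies lying between the same two rows of $H$, in their left-to-right order.

The poles of $K_{j+1}$ are those of $H$, and the $N$ copies of $K_j$ are its *children*. Since $s_{j+1}=\lambda s_j+\lambda+1$, we have $\lambda^j\le s_j\le4\lambda^j$. The degrees are bounded uniformly in $j$.

Place $K_1^+,K_2^+,\dots$ side by side. For $i\le s_j$, join row $i$ of $K_j^+$ to row $i$ of $K_{j+1}^+$, so that the rows become disjoint infinite paths. Join the two poles of each of these top-level graphs $K_j$ by an edge passing to the left around all the earlier ones. Call the resulting plane graph $G_0$.

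Every face of $G_0$ has a finite boundary walk $v_1\dots v_l$. Insert in it a new cycle $u_1\dots u_l$, join $u_i$ to $v_i$ and $v_{i+1}$, and triangulate the inside of the new cycle by a zigzag. This gives a bounded-degree plane triangulation $G$.

### Isoperimetry

**Lemma 12.** Every finite vertex set $A$ of $G$ satisfies $|A|\le C|\partial A|^\beta$, where $C=C(m,k)$.

*Proof.* Every vertex of $G$ is within distance three of a grid vertex. So every vertex of $A$ is within distance three of $\partial A$ or of a grid vertex in $A$. Since degrees are bounded, it suffices to work in $G_0$ and show that a finite set $A$ with boundary $B$ of size $n$ contains at most $Cn^\beta$ grid vertices. We repeatedly use that a path avoiding $B$ either lies in $A$ or avoids $\bar A$.

Each copy $P$ of some $K_j$, at any depth of the construction, has its own grid $\Gamma(P)$. These grids are pairwise disjoint. Write $P^+=P\cup\Gamma(P)$. Call $P$ *rich* if at least half of its rows meet $\bar A$. Then:

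> (∗) If $P$ is not rich, has height $s$, and $|B\cap\Gamma(P)|<s/2$, then some row of $\Gamma(P)$ avoids $\bar A$.

Indeed, more than $s/2$ rows of $P$ avoid $\bar A$, and one of them continues through $\Gamma(P)$ without meeting $B$.

*Copies that are not rich.* In the situation of (∗), every column of $\Gamma=\Gamma(P)$ meeting $A$ also meets $B$. Some column avoids $B$, and hence avoids $\bar A$. So every row of $\Gamma$ meeting $A$ also meets $B$. Therefore $|A\cap\Gamma|\le|B\cap\Gamma|^2$.

If instead $|B\cap\Gamma|\ge s/2$, then $|\Gamma|\le4|B\cap\Gamma|^2$. In total, the grids of non-rich copies contain at most $4n^2$ vertices of $A$.

*Rich copies.* Let $R_j$ be the number of rich copies of $K_j$. An infinite row meeting $\bar A$ meets $B$, so $R_j=0$ unless $s_j\le2n$.

Suppose a non-rich copy $P$ of $K_{j+1}$ has a rich child. We claim $|B\cap P^+|\ge s_j/2$. If not, some row of $P^+$ meets $\bar A$ and avoids $B$, so it lies in $A$. By (∗), another row of $\Gamma(P)$ avoids $\bar A$. Then all $s_{j+1}$ columns of $\Gamma(P)$ meet $B$, a contradiction.

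The sets $P^+$ of a given level are disjoint, and at most one copy of $K_j$ has no parent. So for $s_j\le2n$,
$$R_j\le1+NR_{j+1}+2Nn/s_j\le NR_{j+1}+4Nn\lambda^{-j}.$$
Iterating gives
$$R_j\le4Nn\,N^{-j}\sum_{i\ge0:\ \lambda^i\le2n}(N/\lambda)^i\le CN^{-j}n^\beta.$$
Since $N>\lambda^2$, the grids of rich copies have $\sum_jR_js_j^2\le Cn^\beta$ vertices in total. ∎

### Proof of Theorem 4

Let each vertex be closed with probability $q>0$. Let $2\pi$ be the probability that the poles of $H$ are joined by a closed path, including the poles themselves. Let $\pi_j$ be the corresponding probability in $K_j$, so that $\pi_0=q\ge\pi$. Suppose that
$$2m^2(1-\pi)^k\le1/2.\tag{4}$$

If $\pi_j\ge\pi$, then with probability at least $1/2$ every bundle in $K_{j+1}$ contains a child with a closed pole-to-pole path. This event is independent of the states of the vertices of $H$. So $\pi_{j+1}\ge\pi$, and by induction $\pi_j\ge\pi$ for all $j$.

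By independence, almost surely infinitely many top-level graphs $K_j$ have a closed pole-to-pole path. With the edge joining the poles, each such path forms a closed cycle surrounding all the earlier top-level graphs. Hence there is no infinite open cluster, and $p_c\ge1-q$.

For the second assertion of the theorem, take $m=1$, any $q>0$, and $k$ large enough for (4). Lemma 12 gives the isoperimetric inequality with $d=\beta/(\beta-1)>1$.

For the first assertion, take $m$ large. At $q=1/2$ the rhombus is crossed with probability $1/2$, so $2\pi=1/8$. By continuity there is $q<1/2$ with $\pi\ge1/20$. Then (4) holds with $k=\lceil20\log(4m^2)\rceil$, and so $p_c>1/2$. As $m\to\infty$ we have $\beta\to2$, hence $\beta/(\beta-1)\to2$. ∎
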